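\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\su}{\subseteq}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Weak uniqueness for a class of diffusions]{Weak uniqueness for a class of diffusions with tame discontinuities and oblique reflection on domains with corners of $\R^d$}
\author{Claude}
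\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove uniqueness in law for nondegenerate diffusions in $\R^d$ whose covariance is semialgebraic or, more generally, depends continuously on the position and on finitely many bounded functions definable in an o--minimal structure. The diffusion may be obliquely reflected in a $C^2$ domain with corners, under the completely--$\mathcal S$ condition. This extends the theorems of Bass--Pardoux, Taylor--Williams and Dai--Williams to variable coefficients in every dimension.
\end{abstract}

\maketitle

\section{Introduction.}

The subject of this paper is the class of second order elliptic operators
\begin{equation}\label{e.operator}
\cL u(x)=\frac12\sum_{i,j=1}^d a_{ij}(x)\partial^2_{x_ix_j}u(x)+\sum_{i=1}^d b_i(x)\partial_{x_i}u(x),\quad x\in D,
\end{equation}
where $D$ is either $\R^d$ or a closed domain with corners whose faces $F_i$ carry the oblique boundary conditions $g_i\cdot\nabla u=0$. The matrix $a$ is positive definite, but it may be discontinuous. The associated diffusion is described by the equation
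\begin{equation}\label{e.sde}
X_t=x+M_t+\int_0^t b(X_s)\,ds+\sum_i\int_0^t g_i(X_s)\,dY^i_s .
\end{equation}
A solution consists of continuous adapted processes on some filtered probability space, such that $X$ stays in $D$, $M$ is a local martingale with $M_0=0$ and $d\langle M\rangle_t=a(X_t)\,dt$, and each $Y^i$ starts from $0$, is nondecreasing and increases only when $X\in F_i$. The question is whether \eqref{e.sde} determines the law of $X$.

Equations of this kind occur in piecewise linear filtering, in systems of particles interacting through their ranks and in heavy traffic limits of queueing networks. The trouble lies where several surfaces of discontinuity, or several faces, meet. There the solutions of $u-\cL u=\phi$ are in general too rough for It\^o's formula. Moreover, the process can hit these sets, so they cannot be discarded as polar.

If the only singular set is one hyperplane, the answer is classical. We shall use it in the following form.

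\begin{theorem}\label{t.known} (\cite{SV2,G,KK} and \cite[\S 5]{SV1}) Let $b=0$ and let $a$ be bounded and uniformly positive definite. The law of $X$ is unique, for every starting point, in each of the following cases.

(1) $D=\R^d$, and $a$ is uniformly continuous on $\{x_d>0\}$ and on $\{x_d<0\}$.

(2) $D=\{x_d\geq0\}$, $a$ is uniformly continuous, and the field of reflection is bounded and Lipschitz, with last component bounded below by a positive constant.
\end{theorem}

For $D=\R^d$ and $d\geq3$, measurability of $a$ is not enough, by the counterexamples of Nadirashvili \cite{N} and Safonov \cite{S2}. Uniqueness holds when the discontinuities form a very small set, such as a closed countable set or a closed set of sufficiently small Hausdorff dimension, \cite{CEF,K1,S1}, and under various hypotheses of partial regularity, \cite{K2,KK}. For intersecting interfaces the basic result is due to Bass and Pardoux \cite{BP}: uniqueness holds if $a$ is \emph{constant} on each member of a finite partition of $\R^d$ into polyhedra. To our knowledge it has remained open whether ``constant'' can be replaced by ``continuous'', and whether the interfaces may be curved.

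The situation for reflecting diffusions is parallel. Taylor and Williams \cite{TW} proved existence and uniqueness in law in an orthant, for \emph{constant} data and a completely--$\mathcal S$ reflection matrix. This condition is necessary for existence, \cite{RW}. Dai and Williams \cite{DW} extended the result to convex polyhedra. For variable data, Dupuis and Ishii \cite{DI} obtained pathwise uniqueness under a more restrictive condition on the directions of reflection, while the invariance principle of Kang and Williams \cite{KW} for piecewise smooth domains takes uniqueness in law as a hypothesis. Costantini and Kurtz treated an isolated singular boundary point \cite{CK1} and settled the case of piecewise smooth planar domains \cite{CK2}. For $d\geq3$ there are edges of positive dimension along which the data vary, and we know of no uniqueness theorem for such domains under the completely--$\mathcal S$ condition alone.

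Our aim is to solve both problems in every dimension. We prove that \eqref{e.sde} is well posed when $a(x)=A(x,\sigma(x))$, with $A$ continuous and positive definite and $\sigma$ bounded and semialgebraic, or definable in any o--minimal structure (Theorem \ref{t.whole}). The interfaces may be tangent to each other or have cusps, and $a$ need not have limits at its points of discontinuity. We also prove well--posedness in $C^2$ domains with corners, for continuous $a$ and Lipschitz $g_i$, under the completely--$\mathcal S$ condition (Theorem \ref{t.corners}). Both statements are cases of Theorem \ref{t.main}, in which the two kinds of singularity may occur together.

The proof shares its broad outline with the work of Albanese and Mangino \cite{AM} on the Fleming--Viot operator. They choose charts in which the simplex is the product of an interval and a simplex of lower dimension, obtain estimates for the product operator by induction on the dimension, and then pass to variable coefficients by freezing and patching. Here, near a singular stratum of dimension $k$, suitable charts turn the state space into the product of $\R^k$, a half--line and a spherical link. The inductive hypothesis controls the motion over the link, and the radial variable is then handled by a single compact operator. The gradient estimates of \cite{AM} show that the errors of localization are of lower order. Their counterpart here is the inequality $\alpha<\beta<1$, where $r^\alpha$ is the probability of escaping from distance $r$ from the stratum and $r^\beta$ bounds the oscillation of the resolvents at that distance. A maximum principle takes the place of the Neumann series.

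Several ingredients are borrowed. The Krein--Rutman theorem is applied at the vertex of a cone as in \cite{BP,KwW,TW}. Extremal solutions are used as in Krylov's selection theorem, \cite[Ch.~12]{SV2}. The reduction of a H\"older estimate to a Liouville theorem follows \cite{Si,Se}. Lemma \ref{l.osc} is a variant of the oscillation inequality of \cite{BEK,DW}, and the approximation by small jumps in Lemma \ref{l.compact} is modelled on \cite{KW}.

The material is arranged in two parts. In \S 2 we show that uniqueness extends across a flat edge of codimension at least $2$, first for conical coefficients and then for coefficients with conical tangents. In \S 3 we carry out the induction on the dimension of the singular set and deduce the main results.

\subsection{Notation} We write $B_r(x)$ for the open ball and $\osc_S u$ for the diameter of $u(S)$.

An o--minimal structure on the real field is fixed throughout, and \emph{definable} refers to it, parameters being allowed. The reader may think of semialgebraic or of globally subanalytic sets. We need the following facts, \cite{vdD,DM}.

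(O1) Sets and maps described by first order formulas in terms of definable ones are definable. A bounded definable function on $]0,1[$ has a limit at $0$.

(O2) A definable set is a finite disjoint union of definable $C^2$ cells, which can be chosen so that a given definable map is continuous on each of them. Up to a permutation of the coordinates, a cell of dimension $k$ is the graph of a definable $C^2$ map on an open subset of $\R^k$.

(O3) If $S\neq\emptyset$ is definable, then $\dim(\ov S\setminus S)<\dim S$. Here $\dim\emptyset=-1$.

A definable subset of $\R^l$ is called \emph{thin} if its dimension is less than $l$ or, equivalently, if it is Lebesgue null. The boundary of a definable set and the set of discontinuities of a definable map on $\R^l$ are thin.

By a \emph{cone} we mean a set $K=\{x\in\R^d\mid n_i\cdot x\geq0,\ i\in I\}$ with nonempty interior, where $I$ is finite, possibly empty, and no inequality is redundant. We put $F_i=\{x\in K\mid n_i\cdot x=0\}$ and $I(x)=\{i\mid x\in F_i\}$.

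A \emph{datum} on a relatively open set $O\su K$ is a triple $(a,b,g)$, where $a$ and $b$ are Borel and locally bounded, $a$ is symmetric and locally uniformly positive definite, and the fields $g_i\colon O\to\R^d$ are locally Lipschitz and satisfy the following condition.

(S) If $x\in O$, $y\in\partial K$ and $J=I(y)\su I(x)$, there are numbers $p_j,q_j\geq0$ with
\[
\sum_{j\in J}p_j\,n_j\cdot g_i(x)>0,\qquad \sum_{j\in J}q_j\,n_i\cdot g_j(x)>0,\qquad i\in J.
\]
This is the condition of \cite{DW} for the directions frozen at $x$. If $\sigma\colon\R^d\to\R^N$ is bounded and definable, the datum is called \emph{$\sigma$--tame} when $a(x)=A(x,\sigma(x))$ for some continuous map $A$ from $O\times\R^N$ to the positive definite matrices. It is \emph{tame} if it is $\sigma$--tame for some $\sigma$.

For conditioning and concatenation of solutions at stopping times, measurable selection and localization we refer to \cite[Chs.~6, 12]{SV2} and \cite[Ch.~4]{EK}.

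\section{The case of a flat edge.}

\subsection{Auxiliary results}

A \emph{model} is a datum on the whole cone $K$ such that

(M1) $b=0$, $\lambda\,\mathrm{Id}\leq a\leq\Lambda\,\mathrm{Id}$ for some $\lambda,\Lambda>0$, and $a$ is continuous at every point outside a thin set;

(M2) $|g_i|\leq\Lambda$, and for each $J=I(y)$, $y\in\partial K$, there are numbers $p_j,q_j\geq0$ for which the sums in (S) are at least $1$ for all $x\in K$.

We refer to $K$, $\lambda$, $\Lambda$ and these numbers as the constants of the model. They are unchanged by the rescaling $x\mapsto rx$, $t\mapsto r^2t$. In this subsection a model is fixed, and $c,C$ denote positive numbers depending only on its constants. We write $\cP(x)$ for the set of laws of $(X,Y)$, as $(X,Y)$ ranges over the solutions of \eqref{e.sde} starting from $x$. The model is called \emph{unique} if, for every $x$, all members of $\cP(x)$ give the same law to $X$.

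For each nonempty $J\su I$ there is a vector $\nu_J$ such that
\begin{equation}\label{e.nu}
0\leq\nu_J\cdot x\leq C\sum_{i\in J}n_i\cdot x,\qquad \nu_J\cdot g_i(x)\geq1,\qquad x\in K,\ i\in J.
\end{equation}
Indeed, choose $y$ in the relative interior of the face $\bigcap_{i\in J}F_i$ and set $\nu_J=\sum_{j\in I(y)}p_jn_j$. This linear form vanishes on that face, and the upper bound need only be checked on finitely many generators of $K$.

\begin{lemma}\label{l.osc} Let $\ve\geq0$ and let $x,z,\xi\colon[s,t]\to\R^d$ be continuous, with $x$ taking values in $K$ and $\xi(u_2)-\xi(u_1)\in K$ for $u_1\leq u_2$. Suppose that
\[
x(u)=z(u)+\xi(u)+\sum_i\int_s^u h_i\,dy_i,
\]
where $h_i$ is Borel with values in $g_i(K)$, $y_i$ is continuous and nondecreasing, and $n_i\cdot x\leq\ve$ on the support of $dy_i$. Then
\[
\sum_i\big(y_i(t)-y_i(s)\big)\leq C\big(\osc_{[s,t]}z+\ve\big).
\]
\end{lemma}

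\begin{proof} Put $\delta=\osc_{[s,t]}z+\ve$, and let $J$ be the set of indices for which $y_i$ is not constant. We argue by induction on the cardinality of $J$, the case $J=\emptyset$ being trivial.

For $i\in J$ let $t_i$ be the first time at which $y_i$ takes the value $y_i(t)$, so that $n_i\cdot x(t_i)\leq\ve$. Let $t_*=\min_{i\in J}t_i$. On $[t_*,t]$ fewer of the $y_i$ vary, so their total increase there is at most $C\delta$. Since $n_i\cdot\xi$ is nondecreasing, it follows that $n_i\cdot x(t_*)\leq n_i\cdot x(t_i)+C\delta\leq C\delta$ for $i\in J$. By \eqref{e.nu},
\[
C\delta\geq\nu_J\cdot x(t_*)\geq\nu_J\cdot x(s)-|\nu_J|\delta+\sum_{i\in J}\big(y_i(t_*)-y_i(s)\big).
\]
As $\nu_J\cdot x(s)\geq0$, the increase on $[s,t_*]$ is also at most $C\delta$.
\end{proof}

In particular, every solution satisfies
\begin{equation}\label{e.osc}
\osc_{[s,t]}X+\osc_{[s,t]}Y\leq C\osc_{[s,t]}M .
\end{equation}
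We also use the support theorem for martingales, \cite[\S I.8]{B}. If $\xi$ is Lipschitz and $\xi(0)=0$, then
\begin{equation}\label{e.support}
P\Big(\sup_{t\leq T}|M_t-\xi(t)|\leq\eta\Big)\geq c(\xi,T,\eta,\lambda,\Lambda)>0 .
\end{equation}
(Girsanov's theorem reduces this to $\xi=0$, where one applies It\^o's formula to $(\eta^2-|M|^2)^2$.) If $\xi(t)=te$ with $e\in K$, Lemma \ref{l.osc} shows that on the event in \eqref{e.support}
\begin{equation}\label{e.follow}
|X_t-X_0-te|\leq C\eta,\qquad t\leq T .
\end{equation}

\begin{lemma}\label{l.compact} (1) Let $(a^j,0,g^j)$ be models with the same constants as $(a,0,g)$. Suppose that $g^j_i\to g_i$ locally uniformly, and that $a^j(y_j)\to a(y)$ whenever $y_j\to y$ in $K$ and $y$ lies outside a fixed thin set. If $x_j\to x$ and $P_j$ is the law of a solution for the $j$--th model starting from $x_j$, then $(P_j)$ is relatively compact and its limit points belong to $\cP(x)$.

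(2) $\cP(x)\neq\emptyset$ for every $x\in K$.
\end{lemma}

\begin{proof} (1) The pairs $(M^j,\langle M^j\rangle)$ are tight, and by \eqref{e.osc} so are the pairs $(X^j,Y^j)$. By Skorokhod's theorem we may assume that along a subsequence all these processes converge almost surely, locally uniformly in time. The Stieltjes integrals converge. Thus the limit satisfies \eqref{e.sde}, $Y^i$ increases only on $F_i$, and $M$ is a martingale whose bracket is the limit of the brackets. This bracket has a density between $\lambda\,\mathrm{Id}$ and $\Lambda\,\mathrm{Id}$.

For $h\in C^2(\R^d)$ the occupation formula gives $\int1_{\{h(X)=0\}}\,d\langle h(X)\rangle=0$. Hence $X$ spends no time on a $C^2$ hypersurface, and by (O2) it spends no time on a thin set. Therefore $a^j(X^j_t)\to a(X_t)$ for almost every $t$, and $d\langle M\rangle_t=a(X_t)\,dt$.

(2) Fix $\ve>0$. Given $y\in\partial K$, there are $\eta\in\,]0,\ve]$ and a neighbourhood of $y$ in $K$ on which $n_j\cdot x\leq\ve$ for $j\in I(y)$ and the point $x+\eta\sum_{j\in I(y)}q_jg_j(x)$ is interior to $K$. This follows from (M2). Choose a locally finite covering of $\partial K$ by such neighbourhoods.

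Let $X$ move by the increments of $M=\int a^{1/2}(X_{\ve\lfloor s/\ve\rfloor})\,dW_s$, where $W$ is a Brownian motion. Each time it reaches $\partial K$, let it perform the jump attached to the first neighbourhood containing that point, and add $\eta q_j$ to $Y^j$. After filling in the jumps by segments, Lemma \ref{l.osc} applies and gives \eqref{e.osc} with an additional term $C\ve$. So $X$ and $Y$ are bounded on bounded time intervals. On bounded sets the jumps of $\sum_jY^j$ are bounded below, and hence the jump times do not accumulate. As $\ve\to0$ these processes are tight, with continuous limits, and the argument of (1) shows that each limit is a solution.
\end{proof}

The next lemma rests on the Krylov--Safonov estimate, \cite{KS}, \cite[\S V.7]{B}: if $M$ is a continuous martingale with $\lambda\,\mathrm{Id}\leq d\langle M\rangle/dt\leq\Lambda\,\mathrm{Id}$ starting in $B_1(0)$, and $S\su B_1(0)$ is closed with $|S|\geq\frac13|B_1(0)|$, then $M$ hits $S$ before leaving $B_2(0)$ with probability at least $c(d,\lambda,\Lambda)>0$.

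\begin{lemma}\label{l.holder} There is $\kappa>0$, depending only on the constants of the model, with the following property. Let $x\in K$, $G\geq0$, and let $u$ be bounded and Borel on $K\cap\ov{B_r(x)}$. Suppose that for each $y\in K\cap B_r(x)$ there is $P\in\cP(y)$ such that
\[
|u(y)-Eu(X_\tau)|\leq G\,E\tau
\]
for all bounded stopping times $\tau$ not exceeding the exit time from $B_r(x)$. Then
\[
\osc_{K\cap B_s(x)}u\leq C(s/r)^\kappa\Big(\osc_{K\cap\ov{B_r(x)}}u+Gr^2\Big),\qquad 0<s\leq r .
\]
\end{lemma}

\begin{proof} By scaling we may take $r=1$. Fix $e$ with $|e|=1/2$ and $\delta\in\,]0,1/8[$ with $B_{3\delta}(e)\su K$. Then $B_{3\delta}(x+e)\su K$. Let $u_0$ and $u_1$ be the infimum and the supremum of $u$. Replacing $u$ by $-u$ if necessary, we find a closed set $S\su B_\delta(x+e)$, of measure at least $\frac13|B_\delta(0)|$, on which $u\geq(u_0+u_1)/2$.

Let $y\in K\cap B_{\delta/2}(x)$. By \eqref{e.support} and \eqref{e.follow}, with probability at least $c$ the process remains in $B_1(x)$ up to time $1$ and $X_1\in B_\delta(x+e)$. It is then a martingale until it leaves $B_{2\delta}(x+e)$, which takes an expected time at most $C$. By the Krylov--Safonov estimate and Chebyshev's inequality, $X$ hits $S$ before time $C$ and before leaving $B_1(x)$ with probability at least $c$. Stopping at the first of these three times gives $u(y)\geq u_0+c(u_1-u_0)-CG$. Thus
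\[
\osc_{K\cap B_{\delta/2}(x)}u\leq(1-c)(u_1-u_0)+CG,
\]
and the assertion follows by iteration.
\end{proof}

We now introduce the extremal resolvents. For a Lipschitz function $\phi$ with compact support set
\[
u^+(x)=\max_{P\in\cP(x)}E\int_0^\infty e^{-t}\phi(X_t)\,dt,\qquad u^-(x)=\min_{P\in\cP(x)}E\int_0^\infty e^{-t}\phi(X_t)\,dt .
\]
By Lemma \ref{l.compact} the extrema are attained, $u^\pm$ are semicontinuous, and extremal laws can be chosen as Borel functions of $x$. If $u$ is one of $u^\pm$ and $P\in\cP(x)$ is extremal for it, then
\begin{equation}\label{e.dpp}
u(x)=E\Big[\int_0^\tau e^{-t}\phi(X_t)\,dt+e^{-\tau}u(X_\tau)\Big]
\end{equation}
for every finite stopping time $\tau$. One inequality is obtained by conditioning at $\tau$, the other by continuing after $\tau$ with extremal laws.

Lemma \ref{l.holder}, with $G=2\|\phi\|_\infty$, shows that $u^\pm$ are continuous. They vanish at infinity by \eqref{e.osc}. It follows from \eqref{e.dpp} that
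\begin{equation}\label{e.mart}
u(X_t)-\int_0^t(u-\phi)(X_s)\,ds\quad\text{is a $P$--martingale.}
\end{equation}
If $u^+=u^-$ for every $\phi$, then the one--dimensional distributions of $X$ are determined for every starting point, and by conditioning the model is unique.

\subsection{Consequences for a class of conical operators}

For the rest of \S 2 we assume that
\[
K=\R^k\times K'',\qquad \Sigma=\R^k\times\{0\},\qquad 0\leq k\leq d-2,
\]
where $K''$ is a cone in $\R^{d-k}$, and we write $x=(x',x'')$. Let $T_r$ be the first time at which $|X''|=r$, so that $T_0$ is the hitting time of $\Sigma$. If $|X_0''|<r$, then $T_r<\infty$ almost surely, by repeated use of \eqref{e.support} and \eqref{e.follow} with $e''\neq0$.

We say that a model is \emph{unique off $\Sigma$} if, for every $x\in K\setminus\Sigma$, all members of $\cP(x)$ give the same law to $X$ stopped at $T_0$.

The following barrier is valid for every model. It is here that the codimension of $\Sigma$ matters.

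\begin{lemma}\label{l.barrier} There are $\gamma,\theta_0\in\,]0,1[$, $R\geq1$ and a continuous function $f$ of $x''$, positively homogeneous of degree $1$ and positive on $K\setminus\Sigma$, all depending only on the constants of the model, with the following properties.

(1) If $0<|X_0''|<r$, then $f(X)^\gamma$ stopped at $T_0\wedge T_r$ is a submartingale.

(2) Let $S_r=\{x\in K\mid |x''|=r,\ |x'|\leq Rr\}$, and let $\rho_r$ be the exit time from $\{0<|x''|<r,\ |x'|<Rr\}$. If $0<\theta\leq\theta_0$, $x\in S_{\theta r}$ and $P\in\cP(x)$, then
\[
P(X_{\rho_r}\in S_r)\geq\tfrac12P(T_r<T_0).
\]
\end{lemma}

\begin{proof} Let $\nu=\nu_I$, or $\nu=0$ if $I=\emptyset$. Put $\ve=1/(2\Lambda)$ and $f(x)=\nu\cdot x+\ve|x''|$. On $K\setminus\Sigma$ we have
\[
\ve|x''|\leq f\leq C|x''|,\qquad g_i\cdot\nabla f\geq\frac12,\qquad \cL f\geq\frac{\ve\lambda(d-k-1)}{2|x''|}.
\]
Since $\cL f^\gamma=\gamma f^{\gamma-2}\big(f\cL f-\frac{1-\gamma}2\,a\nabla f\cdot\nabla f\big)$ and $d-k\geq2$, we can fix $\gamma<1$ so close to $1$ that
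\[
\cL f^\gamma\geq c|x''|^{\gamma-2},\qquad g_i\cdot\nabla f^\gamma\geq c|x''|^{\gamma-1}.
\]
It\^o's formula, applied away from $\Sigma$, and bounded convergence give (1).

For (2) we may take $r=1$. Let $H$ be the maximum of $f^\gamma$ on $K\cap\{|x''|\leq1\}$ and set
\[
h(x)=f(x)^\gamma-2H|x'|^2/R^2 .
\]
If $R$ is large, then $\cL h\geq c-CR^{-2}\geq0$ and $g_i\cdot\nabla h\geq c-CR^{-1}\geq0$ for $0<|x''|\leq1$, $|x'|\leq R$. On $S_\theta$ we have $h\geq(\ve\theta)^\gamma-2H\theta^2\geq0$ if $\theta$ is small. Hence $Eh(X_{\rho_1})\geq0$.

Now $h\leq0$ on $\Sigma$, $h\leq H$ on $S_1$, and $h\leq-H$ on the rest of the boundary. Therefore $P(X_{\rho_1}\notin S_1\cup\Sigma)\leq P(X_{\rho_1}\in S_1)$. On the event $\{T_1<T_0\}$ we have $X_{\rho_1}\notin\Sigma$, and (2) follows.
\end{proof}

A model is called \emph{conical} if the $g_i$ are constant and $a(x',rx'')=a(0,x'')$ for all $x\in K$ and $r>0$. Its set of solutions is invariant under translations along $\Sigma$ and under rescaling. A continuous function $U$ on $K$, of at most linear growth, is called \emph{harmonic} if for each $x\in K$ there is some $P\in\cP(x)$ under which $U(X)$ is a martingale.

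\begin{prop}\label{p.KR} For a conical model that is unique off $\Sigma$ there are $c_0>0$ and $0\leq\alpha<\beta<1$ with the following properties.

(1) If $|x''|=1$, $P\in\cP(x)$ and $l\in\N$, then $P(T_{2^l}<T_0)\geq c_02^{-\alpha l}$.

(2) A harmonic function $U$ that depends only on $x''$ and satisfies $|U(x)|\leq C(1+|x|)^\beta$ for some $C$ is constant.
\end{prop}

\begin{proof} Let $\bS=\{y\in K''\mid|y|=1\}$ be the link. For $\varphi\in C(\bS)$ and $y\in\bS$ define
\[
Q\varphi(y)=E\big[\varphi(X''_{T_2}/2);\,T_2<T_0\big],\qquad P\in\cP((0,y)).
\]
This does not depend on the choice of $P$. By conditioning and invariance, for $|x''|=2^j$ and $P\in\cP(x)$ we have
\begin{equation}\label{e.iterate}
E\big[\varphi(2^{-j-l}X''_{T_{2^{j+l}}});\,T_{2^{j+l}}<T_0\big]=Q^l\varphi(2^{-j}x'').
\end{equation}
The expectation defining $Q\varphi$, viewed as a function of the starting point in $\{0<|x''|<2\}$, satisfies the hypothesis of Lemma \ref{l.holder} with $G=0$ on balls of radius $1/2$ centred on $\{0\}\times\bS$. So $Q$ is a compact operator on $C(\bS)$.

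Moreover, $Q\varphi>0$ on $\bS$ whenever $\varphi\geq0$ and $\varphi\neq0$. To see this, choose $y_0\in\bS$ interior to $K''$ with $\varphi(y_0)>0$. The set of interior points of $K$ with $0<|x''|<2$ is connected, because $d-k\geq2$. Hence there is a polygonal path that starts at $(0,y)$ with a short segment in a direction interior to $K$, stays in this set, and finally crosses $\{|x''|=2\}$ radially at $(0,2y_0)$. By \eqref{e.support}, with positive probability the increments of $M$ are as close as we like to those of the path. Then $X$ is close to the path too: on the first segment by \eqref{e.follow}, and afterwards because no reflection takes place.

We apply the Krein--Rutman theorem, \cite[Theorem 19.3]{De}. The spectral radius $\mu$ of $Q$ is a positive, algebraically simple eigenvalue with an eigenfunction $\psi>0$, and all other eigenvalues have smaller modulus. Thus $C(\bS)=\R\psi\oplus V$, where $V$ is closed and invariant and $\|Q^l|_V\|\leq C\mu_1^l$ for some $\mu_1<\mu$.

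Clearly $\mu\leq1$. Lemma \ref{l.barrier}(1) gives $f^\gamma\leq2^\gamma Qf^\gamma$ on $\bS$, and so $\mu\geq2^{-\gamma}$. Hence $\mu=2^{-\alpha}$ with $0\leq\alpha\leq\gamma<1$. We fix $\beta\in\,]\alpha,1[$ such that $2^\beta\mu_1<1$. Property (1) follows from \eqref{e.iterate} and $Q^l1\geq\mu^l\psi/\|\psi\|_\infty$.

To prove (2), we may suppose that $U=0$ on $\Sigma$. For $j\in\Z$ put $U_j(y)=U(0,2^jy)$, $y\in\bS$. Optional stopping and \eqref{e.iterate} give $U_j=Q^lU_{j+l}$ for all $l\in\N$. So the component of $U_j$ in $V$ has norm at most $C_j(2^\beta\mu_1)^l$ for every $l$, and therefore $U_j=c_j\psi$ for some $c_j\in\R$. Using the solution starting from $0$ under which $U(X)$ is a martingale, we get
\[
0=U(0)=c_jE\psi(2^{-j}X''_{T_{2^j}}),
\]
and hence $c_j=0$. Finally, $U(x)=EU(X_{T_{2^j}})=0$ whenever $|x''|<2^j$.
\end{proof}

\begin{prop}\label{p.tangential} For a conical model that is unique, a harmonic function $U$ with $|U(x)|\leq C(1+|x|)^\beta$, $0\leq\beta<1$, depends only on $x''$.
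\end{prop}

\begin{proof} By uniqueness, harmonicity means that $EU(X_t)=U(x)$ for all $x$ and $t$. Hence the harmonic functions form a vector space, invariant under translations along $\Sigma$. Fix $e\in\Sigma$ and put $\Delta U=U(\cdot+e)-U$.

If a harmonic function has growth exponent $\beta'\geq\kappa$, then Lemma \ref{l.holder} with $r=2(1+|x|+|e|)$ shows that its image under $\Delta$ has growth exponent $\beta'-\kappa$. If $\beta'<\kappa$, the same lemma with $r\to\infty$ shows that the function is constant. Therefore $\Delta^lU=0$ for some $l$. So $j\mapsto U(x+je)$ is a polynomial on $\Z$ of sublinear growth, that is, a constant.
\end{proof}

\subsection{Uniqueness for a class of diffusions near a flat edge}

A conical model $(a^z,0,g^z)$ is called a \emph{tangent} at $z\in\Sigma$ of a given model if it has the same constants, $g_i^z=g_i(z)$, and
\[
a(z+ry)\to a^z(x)\quad\text{as } r\downarrow0,\ y\to x,
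\]
for every $x\in K$ outside a thin set. A conical model is its own tangent at each point of $\Sigma$. By Lemma \ref{l.compact}, solutions rescaled about $z$ converge, along subsequences, to solutions for the tangent.

\begin{prop}\label{p.decay} Suppose that a model has at $z\in\Sigma$ a tangent that is unique off $\Sigma$, and let $\beta$ be the exponent given by Proposition \ref{p.KR} for this tangent. Assume that either the model is conical, or the tangent is unique. Then, for $u=u^+$ and for $u=u^-$,
\[
\sup_{r>0}r^{-\beta}\omega(r)<\infty,\qquad\text{where }\ \omega(r)=\osc_{K\cap\ov{B_r(z)}}u .
\]
\end{prop}

\begin{proof} Suppose not. Since $u$ is bounded, there are $r_j\to0$ such that
\[
r_j^{-\beta}\omega(r_j)\to\infty,\qquad r_j^{-\beta}\omega(r_j)\geq\tfrac12\sup_{r\geq r_j}r^{-\beta}\omega(r).
\]
The functions $U_j(x)=(u(z+r_jx)-u(z))/\omega(r_j)$ have oscillation $1$ on $K\cap\ov{B_1(0)}$ and satisfy $|U_j(x)|\leq2(1+|x|)^\beta$. By \eqref{e.mart}, from each point there is a solution for the rescaled model under which $U_j(X_t)-\int_0^tG_j(X_s)\,ds$ is a martingale, where
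\[
\|G_j\|_\infty\leq2\|\phi\|_\infty\,r_j^2/\omega(r_j)\to0 .
\]
By Lemma \ref{l.holder} a subsequence converges locally uniformly to a nonconstant function $U$ with $|U(x)|\leq2(1+|x|)^\beta$. By Lemma \ref{l.compact}, $U$ is harmonic for the tangent; the uniform integrability needed here follows from \eqref{e.osc}.

We claim that $U$ depends only on $x''$. If the tangent is unique, this is Proposition \ref{p.tangential}. If the model is conical, translation invariance shows that $u$ is Lipschitz in $x'$, with the same constant as $\phi$. The Lipschitz constant of $U_j$ in $x'$ is then $O(r_j/\omega(r_j))$, which tends to $0$ because $\beta<1$. In both cases we reach a contradiction with Proposition \ref{p.KR}(2).
\end{proof}

We come to the theorem on which the induction rests.

\begin{theorem}\label{t.edge} Suppose that a model is unique off $\Sigma$ and has, at every point of $\Sigma$, a tangent that is unique off $\Sigma$. Then the model is unique.
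\end{theorem}

\begin{proof} We first prove the theorem under the additional assumption that the model is conical or that all these tangents are unique. This suffices. Indeed, the conical case shows that each tangent is unique, and then the second case applies.

Fix $\phi$ and let $w=u^+-u^-\geq0$. This function is continuous and vanishes at infinity. Suppose that $w_0=\max w>0$. Let $x\notin\Sigma$, and let $\rho$ be the exit time from a bounded open neighbourhood of $x$ disjoint from $\Sigma$. The extremal laws for $u^+$ and for $u^-$ give the same law to $X$ stopped at $\rho$. So \eqref{e.dpp} yields
\begin{equation}\label{e.w}
w(x)=E\big[e^{-\rho}w(X_\rho)\big].
\end{equation}
Since $\rho>0$, we have $w<w_0$ on $K\setminus\Sigma$. The maximum is therefore attained at a point of $\Sigma$, which we may take as the origin. Let $c_0,\alpha,\beta$ be given by Proposition \ref{p.KR} for the tangent at this point, and set
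\[
v=w_0-w\geq0,\qquad \ell(r)=\min_{S_r}v>0 .
\]
Since $v(0)=0$, Proposition \ref{p.decay} gives
\begin{equation}\label{e.upper}
\ell(r)\leq Cr^\beta,\qquad r>0 .
\end{equation}

We now bound $\ell$ from below. Let $\theta=2^{-l}\leq\theta_0$. For $x\in S_{\theta r}$, \eqref{e.w} and Lemma \ref{l.barrier}(2) imply
\begin{equation}\label{e.step}
v(x)\geq Ev(X_{\rho_r})\geq\tfrac12P(T_r<T_0)\,\ell(r).
\end{equation}
The paths that enter $\{|x''|>1\}$ before meeting $\Sigma$ form an open set. For paths starting in $S_\theta$, this set lies between $\{T_2<T_0\}$ and $\{T_1<T_0\}$. Hence Lemma \ref{l.compact} and Proposition \ref{p.KR}(1) give
\[
\liminf_{r\to0}\ \inf_{x\in S_{\theta r}}\ \inf_{P\in\cP(x)}P(T_r<T_0)\geq c_0(\theta/2)^\alpha .
\]
Choose $\beta'\in\,]\alpha,\beta[$, and then $\theta$ so small that $\frac14c_0(\theta/2)^\alpha\geq\theta^{\beta'}$. By \eqref{e.step} there is $r_0>0$ such that $\ell(\theta r)\geq\theta^{\beta'}\ell(r)$ for $r\leq r_0$. Thus $\ell(\theta^jr_0)\geq\theta^{j\beta'}\ell(r_0)$ for all $j\in\N$, which contradicts \eqref{e.upper}. Therefore $u^+=u^-$ for every $\phi$, and the model is unique.
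\end{proof}

\section{The general case.}

We now remove the singular set one dimension at a time.

\subsection{Inductive Hypotheses and Consequences}

A datum is called \emph{locally unique} at $z$ if there is a neighbourhood of $z$ such that any two solutions, started at the same point of it and stopped on leaving it, give the same law to $X$. We use two standard facts.

(L1) If a datum is locally unique at every point of a relatively open set, then the law of $X$ is unique up to the limit of the exit times from the compact subsets of that set, \cite[\S 6.6]{SV2}, \cite[\S 4.6]{EK}.

(L2) A $C^2$ change of variables $\Psi$ that carries faces to faces transforms solutions into solutions. By It\^o's formula, the new coefficients are $D\Psi\,a\,D\Psi^T$, $\cL\Psi$ and $D\Psi\,g_i$. They form a datum, and condition (S) is preserved.

Given a tame datum and a point $z$ of its domain, let $K_z$ be the cone defined by the inequalities with $i\in I(z)$. It coincides with $K$ near $z$. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ near $z$ and supported in a small ball, and put
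\begin{equation}\label{e.cut}
\hat a=\chi a+(1-\chi)\,\mathrm{Id},\qquad \hat g_i=\chi g_i+(1-\chi)g_i(z).
\end{equation}

\begin{lemma}\label{l.cut} If the ball is small enough, $(\hat a,0,\hat g)$ is a model on $K_z$. The datum has solutions, starting from any point near $z$, up to the exit time from a neighbourhood of $z$. If the model is unique, the datum is locally unique at $z$.
\end{lemma}

\begin{proof} Property (M1) follows from tameness. Property (M2) follows from (S) at $z$, since $\hat g_i$ is uniformly close to $g_i(z)$. Lemma \ref{l.compact}(2) and Girsanov's theorem give the stopped solutions.

Conversely, let a solution for the datum be stopped on leaving a neighbourhood on which $\chi=1$. A Girsanov transformation removes its drift, and the resulting process can be continued as a solution for the model. So its law is determined. The original law is recovered through the density
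\[
\exp\Big(\int a^{-1}b\cdot dM-\frac12\int a^{-1}b\cdot b\,ds\Big),
\]
the integrals being taken up to the exit time. For the process without drift we have $M=\int1_{\{X\notin\partial K\}}\,dX$, because $X$ spends no time on $\partial K$ and the $Y^i$ increase only there. Hence the joint law of $X$ and this density is determined by the law of $X$.
\end{proof}

The induction runs downwards on the integer $k$ in the following statement, with $d$ fixed.

\begin{hypotheses}[\bf Inductive Hypothesis $H(k)$]\label{Hypo} For every cone $K\su\R^d$ and every bounded definable map $\sigma$ on $\R^d$ there is a closed definable set $Z\su K$, with $\dim Z\leq k$, such that every $\sigma$--tame datum on a relatively open set $O\su K$ is locally unique at each point of $O\setminus Z$.
\end{hypotheses}

By Theorem \ref{t.known}(1) and Lemma \ref{l.cut}, $H(d-1)$ holds with
\begin{equation}\label{e.Z}
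Z=\partial K\cup\big(K\cap\ov{\{\text{discontinuities of }\sigma\}}\big).
\end{equation}

\begin{prop}\label{p.link} Let $0\leq k\leq d-2$ and suppose that $H(k)$ holds. Then every tame conical model on $\R^k\times K''$ is locally unique at each point outside $\Sigma$, and hence unique off $\Sigma$.
\end{prop}

\begin{proof} The set of points at which local uniqueness fails is invariant under dilations and under translations along $\Sigma$. If it contained a point outside $\Sigma$, it would contain an open half of a plane of dimension $k+1$. This is excluded by $H(k)$. The last assertion follows from (L1).
\end{proof}

The next lemma provides the tangents.

\begin{lemma}\label{l.tame} Let $0\leq k<d$, let $\sigma$ be bounded and definable on $\R^k\times\R^{d-k}$, and set $\sigma_0(\zeta,y)=\lim_{r\downarrow0}\sigma(\zeta,ry)$. For every $\zeta$ outside a thin subset of $\R^k$ there is a thin set $N_\zeta\su\R^{d-k}$ such that
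\begin{equation}\label{e.tame}
\sigma(\zeta_1,ry_1)\to\sigma_0(\zeta,y)\quad\text{as }(\zeta_1,y_1)\to(\zeta,y),\ r\downarrow0,\qquad y\notin N_\zeta .
\end{equation}
\end{lemma}

\begin{proof} By (O1), $\sigma_0$ exists and is definable. For $i,j\in\N$ consider the definable set
\[
E_{ij}=\big\{(\zeta,y)\ \big|\ |\sigma(\zeta,ry)-\sigma_0(\zeta,y)|\leq1/i\ \text{ for all }0<r<1/j\big\}.
\]
For each $i$ these sets cover $\R^d$, and their boundaries are null. So almost every point is a point of continuity of $\sigma_0$ and lies, for every $i$, in the interior of some $E_{ij}$. At such a point the convergence in \eqref{e.tame} holds.

The set where the convergence fails is thus null, and it is definable by (O1). Let $N_\zeta$ be its fibre over $\zeta$. The set of those $\zeta$ for which $N_\zeta$ has nonempty interior is definable, and it is null by Fubini's theorem.
\end{proof}

\subsection{Uniqueness for a class of diffusions with tame coefficients on a cone}

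\begin{theorem}\label{t.step} If $0\leq k\leq d-1$ and $H(k)$ holds, then $H(k-1)$ holds.
\end{theorem}

\begin{proof} Fix $K$ and $\sigma$, and let $Z$ be given by $H(k)$. If $k=d-1$, we take the set \eqref{e.Z}. Apply (O2), in orthonormal coordinates of the linear span of each face of $K$ (including $K$ itself), to the part of $Z$ in the relative interior of that face. This decomposes $Z$ into finitely many disjoint cells.

Let $\Gamma$ be a cell of dimension $k$, lying in the relative interior of the face $F$. There are orthonormal coordinates $(\zeta,\eta,\xi)$ in which the span of $F$ is $\{\xi=0\}$ and
\[
\Gamma=\{(\zeta,\pi(\zeta),0)\mid\zeta\in\Omega\},
\]
with $\Omega\su\R^k$ open and $\pi$ definable and $C^2$. On $\Omega\times\R^{d-k}$ consider the change of variables
\[
\Psi(\zeta,\eta,\xi)=(\zeta,\eta-\pi(\zeta),\xi).
\]
The cone $K_z$ is the same for all $z\in\Gamma$, and its inequalities involve only $\xi$. Hence it has the form $\R^k\times K''$, and $\Psi$ preserves it together with its faces. Moreover, $\Psi$ maps $\Gamma$ onto an open subset of $\Sigma=\R^k\times\{0\}$. Let $\tilde\sigma=\sigma\circ\Psi^{-1}$, extended by $0$. This map is bounded and definable, and locally $\Psi$ transforms $\sigma$--tame data into $\tilde\sigma$--tame data and conversely. We call a point of $\Gamma$ exceptional if its coordinate $\zeta$ belongs to the thin set given by Lemma \ref{l.tame} for $\tilde\sigma$.

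Let $Z'$ be the closure of the union of the cells of dimension less than $k$, of the sets $\ov\Gamma\setminus\Gamma$ for all cells $\Gamma$, and of the exceptional points. This set is definable, and $\dim Z'\leq k-1$ by (O3). It depends only on $K$ and $\sigma$. It remains to prove that every $\sigma$--tame datum is locally unique at each point $z\in Z\setminus Z'$ of its domain.

Such a point lies in a cell $\Gamma$ of dimension $k$. Near $z$ the set $Z$ coincides with $\Gamma$ and contains no exceptional point. Passing to the coordinates $\Psi$, we find a ball $B$ centred at $\Psi(z)$ with these properties:

(i) every $\tilde\sigma$--tame datum on $K_z\cap B$ is locally unique at each point outside $\Sigma$;

(ii) \eqref{e.tame} holds for $\tilde\sigma$ whenever $(\zeta,0)\in B$.

\noindent Form the model \eqref{e.cut} from the transformed datum, with $\chi$ supported in $B$. Its matrix has the form $\hat a(x)=\hat A(x,\tilde\sigma(x))$, where $\hat A$ is continuous and equals $\mathrm{Id}$ for $x$ outside the support of $\chi$. By (L2) and Lemma \ref{l.cut} it suffices to show that this model is unique.

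Suppose first that $k=d-1$. Then $K_z$ is either $\R^d$ or a half--space bounded by $\Sigma$. By \eqref{e.Z}, $\hat a$ is continuous on $K_z\setminus\Sigma$. By (ii), used for one positive and one negative value of $y$, it has a limit from either side at each point of $\Sigma$. It is constant outside a bounded set, so it is uniformly continuous on each of the open half--spaces contained in $K_z$. Its values on $\Sigma$ are immaterial, since solutions spend no time there. Thus Theorem \ref{t.known} applies.

Now let $k\leq d-2$. At the points of $B\setminus\Sigma$ the model is locally unique by (i). Outside the support of $\chi$ it coincides with a model having constant coefficients, to which Proposition \ref{p.link} applies. By (L1), the model is unique off $\Sigma$.

At a point $z_1=(\zeta,0)\in B$, property (ii) shows that the model has the tangent
\[
a^{z_1}(x)=\hat A\big(z_1,\tilde\sigma_0(\zeta,x'')\big),\qquad g_i^{z_1}=\hat g_i(z_1).
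\]
This is a tame conical model, because $\tilde\sigma_0(\zeta,\cdot)$ is bounded, definable and homogeneous of degree $0$. At the remaining points of $\Sigma$ there is a tangent with constant coefficients. All these tangents are unique off $\Sigma$ by Proposition \ref{p.link}. Theorem \ref{t.edge} now shows that the model is unique.
\end{proof}

\subsection{The main results}

Let $D\su\R^d$ be closed, and let $F_i$ be finitely many closed subsets of $\partial D$. We call equation \eqref{e.sde} \emph{locally tame} if each point of $D$ has an open neighbourhood with a $C^2$ diffeomorphism that carries $D$ onto a relatively open subset of a cone, the sets $F_i$ meeting the neighbourhood onto the corresponding parts of the facets, and the coefficients into a tame datum. The diffeomorphisms need not be definable. Solutions are considered up to their explosion time, the limit of the exit times from bounded sets.

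\begin{theorem}\label{t.main} Let $d\geq1$ and let \eqref{e.sde} be locally tame. Then for every $x\in D$ there is a solution starting from $x$, and the law of $X$ is unique. The process $X$ is strong Markov. It does not explode if $D$ is compact.
\end{theorem}

\begin{proof} We know that $H(d-1)$ holds. Applying Theorem \ref{t.step} $d$ times, we obtain $H(-1)$: every tame datum is locally unique at every point. Uniqueness in $D$ follows from (L2) and (L1), and the strong Markov property follows from uniqueness by conditioning.

For existence, choose a locally finite covering of $D$ by relatively open sets, each with compact closure in a larger one on which Lemma \ref{l.cut} provides stopped solutions, and concatenate these solutions. A compact set meets only finitely many members of the covering. By \eqref{e.osc} and Girsanov's theorem, there is $t_0>0$ such that every step begun in that compact set lasts at least $t_0$ with conditional probability at least $1/2$. So the steps can accumulate in finite time only if $X$ leaves every compact set.
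\end{proof}

The case without boundary is the announced extension of \cite{BP}.

\begin{theorem}\label{t.whole} Let $b$ be bounded and Borel on $\R^d$. Let $a(x)=A(x,\sigma(x))$ be bounded, where $A$ is continuous and positive definite on $\R^d\times\R^N$ and $\sigma$ is bounded and definable. Then the martingale problem for the operator \eqref{e.operator} on $\R^d$ is well posed. In particular, this holds in each of the following cases.

(1) $a$ is bounded, uniformly positive definite and definable, for instance semialgebraic.

(2) $a=\sum_{j=1}^N1_{E_j}a_j$, where $E_1,\ldots,E_N$ is a partition of $\R^d$ into definable sets and the matrices $a_j$ are bounded, continuous and positive definite on $\R^d$.
\end{theorem}

\begin{proof} Apply Theorem \ref{t.main} with $D=\R^d$. There is no explosion, since the coefficients are bounded. In case (1) take $\sigma=a$, and let $A(x,\cdot)$ be the nearest point projection onto a convex set $\{\lambda\,\mathrm{Id}\leq s\leq\Lambda\,\mathrm{Id}\}$ of symmetric matrices containing the values of $a$. In case (2) take $\sigma=j$ on $E_j$, and let $A(x,\cdot)$ interpolate linearly between the values $A(x,j)=a_j(x)$ and be constant outside $[1,N]$.
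\end{proof}

Recall that a square matrix is completely--$\mathcal S$ if each of its principal submatrices maps some nonnegative vector to a vector with positive entries. The transpose of such a matrix is again completely--$\mathcal S$, \cite{RW}.

\begin{theorem}\label{t.corners} Let $D=\{h_1\geq0,\ldots,h_N\geq0\}$ and $F_i=D\cap\{h_i=0\}$, where $h_i\in C^2(\R^d)$. Let $a$ be continuous and positive definite, $b$ Borel and locally bounded, and $g_i$ locally Lipschitz. Suppose that at every $x\in\partial D$ the vectors $\nabla h_i(x)$ with $h_i(x)=0$ are linearly independent, and that the matrix
\[
\big(\nabla h_i(x)\cdot g_j(x)\big)_{h_i(x)=h_j(x)=0}
\]
is completely--$\mathcal S$. Then the conclusions of Theorem \ref{t.main} hold. They also hold, for the same class of coefficients, if $D$ is any convex polyhedron with nonempty interior and {\rm(S)} is satisfied in the tangent cone at each boundary point.
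\end{theorem}

\begin{proof} Near $x\in\partial D$, complete the functions $h_i$ vanishing at $x$ to a $C^2$ system of coordinates. In these coordinates $D$ is the product of an orthant and a Euclidean space. The two halves of (S) say that the transpose of the displayed matrix, and the matrix itself, are completely--$\mathcal S$. A continuous matrix $a$ is $\sigma$--tame for constant $\sigma$. So the equation is locally tame. For a polyhedron, translations serve as charts.
\end{proof}

\begin{example}\rm (1) Let $\sigma(x)$ record the ordering of the coordinates $x_1,\ldots,x_d$. Theorem \ref{t.whole} gives uniqueness in law for nondegenerate systems of particles whose bounded covariance depends arbitrarily on their ranks and continuously on their positions. Triple collisions are allowed.

(2) Write $x=(x',x'')$ and let $\sigma(x)=x''/|x''|$, with $\sigma=0$ for $x''=0$. We obtain uniqueness for every bounded, continuous, positive definite function of $x$ and $x''/|x''|$. For $d=3$ and $x'\in\R$, this allows a line of discontinuities, which the process may hit and along which the angular profile of $a$ varies.
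\end{example}

\begin{remark}\rm Some hypothesis on $a$ beyond measurability is needed for $d\geq3$, by \cite{N,S2}, and the completely--$\mathcal S$ condition is necessary already for constant data in an orthant, by \cite{RW}. Theorem \ref{t.main} concerns semimartingale solutions in domains that are locally $C^2$--diffeomorphic to convex polyhedra. It does not cover boundary cusps, which are treated for $d=2$ in \cite{CK2}.
\end{remark}

\end{document}
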